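\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{lemm}[theo]{Lemma}

\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{exam}[theo]{Example}

\newcommand{\vt}{\mathbin{\overline{\otimes}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\II}{\mathrm{II}_1}
\begin{document}

\title{Elementary Equivalence of Tensor Product Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that tensor products of $\II$ factors do not preserve elementary equivalence, and that the failure occurs for every pair of complete theories. If $M$ is a separable non-McDuff $\II$ factor, the second tensor factor can be prescribed: for every separable $\II$ factor $P$, there is a separable factor $N$ elementarily equivalent to $M$ such that $N\vt P$ and $M\vt P$ have no isomorphic ultrapowers. Hence matrix algebras are the only separable finite factors $P$ for which tensoring with $P$ preserves elementary equivalence. We also give explicit examples. For instance, $L(\mathbf{F}_2)\vt R$ is not elementarily equivalent to $L(\mathbf{F}_2)^\omega\vt R$.
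\end{abstract}

\maketitle
\section{Introduction}

In this paper, we give a negative answer to the question whether tensor products of tracial von Neumann algebras preserve elementary equivalence.

Two $\II$ factors are elementarily equivalent, written $M\equiv N$, exactly when they have isomorphic ultrapowers. The systematic study of this relation began with Farah--Hart--Sherman \cite{FHS2}, \cite{FHS3}. Boutonnet--Chifan--Ioana \cite{BCI} found continuum many classes, and factors without property Gamma have since been distinguished by Chifan--Ioana--Kunnawalkam Elayavalli \cite{CIK}, Peterson \cite{Pe} and Ando--Goldbring \cite{AG}. A basic problem is how the relation behaves under the standard constructions. Direct integrals are understood by the work of Farah--Ghasemi \cite{FG} and Gao--Jekel \cite{GJ}. For tensor products, the question is whether $M\equiv N$ implies $M\vt P\equiv N\vt P$ (see Farah--Ghasemi \cite{FG} and the survey of Goldbring--Hart \cite{GH}). Farah--Ghasemi proved that it does when $P$ is of type I. The analogous statement for $C^*$-algebras already fails for $C([0,1])$ (Section 3.10 of \cite{FHL}), so that counterexample has no tracial counterpart. To our knowledge, the question has remained open when $P$ is a $\II$ factor, in particular when $P$ is the hyperfinite $\II$ factor $R$.

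\bigskip

Our main result is Theorem \ref{main}. For every separable non-McDuff $\II$ factor $M$ and every separable $\II$ factor $P$, it gives a separable $N\equiv M$ with $N\vt P\not\equiv M\vt P$. Neither hypothesis can be dropped: the conclusion fails when $P$ is a matrix algebra, and for $P=R$ it fails whenever $M$ is McDuff. If both factors may be replaced by elementarily equivalent ones, no hypothesis is needed, so the theories of two $\II$ factors never determine the theory of their tensor product. For concrete factors, we show that $N$ can be taken to be an ultrapower of $M$, at the cost of separability (Theorem \ref{explicit}).

One step of the proof is related to the mechanism behind Shimada's study \cite{S} of Rohlin flows on an amalgamated free product $M=A*_DA$, which goes back to Popa \cite{P1} and Ueda \cite{U}. An element which almost commutes with the two generating unitaries of $M$ is close to the abelian algebra $D$, and this severely restricts what inner automorphisms can approximate (Lemmas 4.1 and 4.2 of \cite{S}). We prove a similar restriction on inner automorphisms of $M\vt P$. They move every matrix subfactor of $M$ into the commutant of the two unitaries, but they move no $\II$ subfactor of $M$ even approximately into it (Lemma \ref{sep}). A theorem of Marrakchi \cite{Ma} extends this to all non-McDuff factors. Hence a single formula in $M\vt P$ can tell finite from infinite. We use it to define the standard natural numbers in the tensor product (Theorem \ref{code}), and we conclude by a diagonal argument.

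We also borrow the following ideas. Definability of commutants with spectral gap is from Goldbring \cite{G}; see Farah--Jekel--Pi \cite{FJP} for its use with finite dimensional algebras. The separation of representations by property (T) goes back to Connes \cite{C}. Group elements are recognized through the comultiplication, as in Ioana--Popa--Vaes \cite{IPV}. Lemma \ref{compare} adapts Dedekind's proof of the uniqueness of the natural numbers, and Lemma \ref{model} adapts the cohesive powers of computability theory, which descend from Skolem's nonstandard model.

\section{Preliminaries}

Throughout, $\tau$ is the trace, $E_B$ is the trace preserving conditional expectation onto $B$, and $\omega$ is a free ultrafilter on $\mathbf{N}$. Separability refers to the predual. For tuples we set $d(x,y):=\max_i\|x_i-y_i\|_2$, and $\dist$ refers to this metric.

\subsection{Elementary equivalence}
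\label{logic}

For the facts below, we refer to Ben Yaacov--Berenstein--Henson--Usvyatsov \cite{BBHU} and Farah--Hart--Sherman \cite{FHS2}. All variables and parameters range over the operator norm unit ball. A \emph{rational formula} is built from the functions $\mathrm{Re}\,\tau(p(x))$, where $p$ is a $*$-polynomial over $\mathbf{Q}(i)$, by rational polynomials, $\max$, $\min$, $\sup$ and $\inf$. A \emph{formula} is a limit of rational formulas in finitely many variables, uniformly over all $\II$ factors. Formulas are uniformly $d$-continuous. They are closed under continuous functions, and under $\sup$ and $\inf$ over the unit ball or the unitary group.

We write $L_1\equiv L_2$ if every formula without free variables has the same value in $L_1$ and $L_2$. For an inclusion, $L\prec\mathcal{C}$ means that every formula with parameters in $L$ has the same value in both algebras. We freely use \L o\'s's theorem, the Tarski--Vaught test and the downward L\"owenheim--Skolem theorem.

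If $L_1\equiv L_2$, then both embed elementarily into a $\II$ factor $\mathcal{C}$ which is $\lambda$-saturated for some cardinal $\lambda>|L_1|,|L_2|$. We call it a \emph{common saturated extension}. Infima are attained in $\mathcal{C}$. If $b'\in\mathcal{C}$ has the same type as a tuple $b\in L_i$, that is, if all formulas agree on them, then some elementary embedding $L_i\to\mathcal{C}$ sends $b$ to $b'$.

A nonempty closed set $I$ of tuples in $L$ is \emph{definable} if $\dist(v,I)=\Psi(v,b)$ for a formula $\Psi$ and a tuple $b$ in $L$. Let $L\prec\mathcal{C}$. By Section 9 of \cite{BBHU}, the function $\Psi(\cdot,b)$ computed in $\mathcal{C}$ is the distance to its zero set $I^*$. Moreover, for every formula $\varphi(v,y)$, a single formula in $(y,b)$ gives $\inf_{v\in I}\varphi(v,y)$ in $L$ and $\inf_{v\in I^*}\varphi(v,y)$ in $\mathcal{C}$. Thus we may quantify over $I$ when we pass statements between $L$ and $\mathcal{C}$.

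\subsection{Non-McDuff factors}

We consider unitaries $w_1,\dots,w_k$ of a $\II$ factor $M$ and a constant $K$ with
\begin{equation}
\label{nil}
 \|x\|_2\leq K\max_i\|[x,w_i]\|_2\quad\text{for all }x\in M\text{ with }x^2=0 .
\end{equation}
We have $x^2=0$ if and only if $x=(1-p)xp$ for a projection $p$. Since projections lift, \eqref{nil} passes to $M^\omega$.

\begin{exam}
\label{afp}
Let $M=A*_DA=D\rtimes_{\alpha*\alpha}\mathbf{F}_2$ be the factor in Section 3 of Shimada \cite{S}. Here both generators $a,b$ act on the diffuse abelian algebra $D$ by the same ergodic trace preserving automorphism $\alpha$. Set $w_1:=\lambda_a$ and $w_2:=\lambda_b$. For $x=\sum_gx_g\lambda_g$, the $14\epsilon$ lemma of Murray--von Neumann \cite{MvN}, applied to $g\mapsto\|x_g\|_2$, gives
\[ \|x-E_D(x)\|_2\leq14\max_i\|[x,w_i]\|_2 . \]
Let $x=(1-p)xp$. Since $y:=E_D(x)$ is normal, we have $\|(1-p)yp\|_2=\|py(1-p)\|_2\leq\|x-y\|_2$. Hence $\|x\|_2\leq2\|x-y\|_2$, and \eqref{nil} holds with $K=28$. With $D=\mathbf{C}$, the same computation applies to $L(\mathbf{F}_2)$.
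\end{exam}

The general case follows from the next theorem, in which we have written the elements of a finite set as linear combinations of unitaries.

\begin{theo}\textup{(Theorem C of Marrakchi \cite{Ma})}
\label{marr}
A separable $\II$ factor is non-McDuff if and only if it satisfies \eqref{nil} for some $w_1,\dots,w_k$ and $K$.
\end{theo}

We also need local quantization.

\begin{theo}\textup{(Theorem A.1.2 of Popa \cite{P2})}
\label{lq}
Let $B\subset L$ be $\II$ factors, let $\mathcal{F}\subset L$ be finite and let $\epsilon>0$. Then there is a nonzero projection $e\in B$ with $\|eze-E_{B'\cap L}(z)e\|_2\leq\epsilon\|e\|_2$ for $z\in\mathcal{F}$.
\end{theo}

We may take $\tau(e)$ arbitrarily small. Indeed, apply the theorem with $\epsilon/|\mathcal{F}|$, split $e$ into small projections of $B$, and keep one with the least sum of squared relative errors.

\section{Construction of definable sets}

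Here we construct a definable copy of $\mathbf{N}$ in tensor products. Its elements will be representations of $\Gamma:=\mathbf{Z}^3\rtimes SL_3(\mathbf{Z})$. This group has property (T) (Example 1.7.4 of Bekka--de la Harpe--Valette \cite{BHV}). Fix a finite symmetric generating set $S$ and $\kappa\geq1$ such that, in every unitary representation, each vector $\xi$ is within $\kappa\max_{g\in S}\|g\xi-\xi\|$ of the invariant vectors.

We identify a homomorphism $\rho:\Gamma\to U(L)$ with the tuple $(\rho(g))_{g\in S}$. Consider the nonnegative formulas
\begin{gather*}
 \delta(\pi,\rho):=\inf_{u\text{ unitary}}d(u\pi u^*,\rho),\qquad c_\rho(x):=\max_{g\in S}\|[x,\rho(g)]\|_2,\\
 \zeta(x,\rho):=c_\rho(x)+\sup_y\bigl(\|[x,y]\|_2-2\kappa c_\rho(y)\bigr).
\end{gather*}

\begin{lemm}
\label{kazh}
Let $L$ be a $\II$ factor and let $\pi,\rho:\Gamma\to U(L)$ be homomorphisms.

\textup{(1)} Let $Z$ be the center of $\rho(\Gamma)'\cap L$ and let $x$ be a contraction. Then $\|x-E_Z(x)\|_2\leq\kappa\zeta(x,\rho)$, and $\zeta(x,\rho)=0$ if $x\in Z$.

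\textup{(2)} If $\pi(\Gamma)'\cap L$ and $\rho(\Gamma)'\cap L$ are factors and $\delta(\pi,\rho)<1/\kappa$, then $\pi$ and $\rho$ are unitarily conjugate.
\end{lemm}

\begin{proof}
(1) Set $B:=\rho(\Gamma)'\cap L$. By the choice of $\kappa$,
\begin{equation}
\label{gap}
 \|y-E_B(y)\|_2\leq\kappa c_\rho(y)\quad\text{for }y\in L .
\end{equation}
If $x\in Z$, this gives $\|[x,y]\|_2\leq2\kappa c_\rho(y)$, so $\zeta(x,\rho)=0$. For general $x$ and $y\in U(B)$, we have $\|[E_B(x),y]\|_2\leq\|[x,y]\|_2\leq\zeta(x,\rho)-c_\rho(x)$. Averaging over $U(B)$ gives the same bound for $\|E_B(x)-E_Z(x)\|_2$. Now add \eqref{gap} for $x$.

(2) We may assume $d(\pi,\rho)<1/\kappa$. Consider the representation $\xi\mapsto\pi(g)\xi\rho(g)^*$ on $L^2(L)$. The projection of $1$ onto its invariant vectors is a nonzero intertwiner in $L$. So the commutant of $\pi\oplus\rho$ in $M_2(L)$ has a nonzero off-diagonal corner, and its two diagonal corners are factors. Hence it is a factor. In it, $e_{11}$ and $e_{22}$ have the same trace and are therefore equivalent.
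\end{proof}

Set $\Gamma_n:=2^n\mathbf{Z}^3\rtimes SL_3(\mathbf{Z})$, and let $\lambda_n$ be the representation of $\Gamma$ on $\ell^2(\Gamma/\Gamma_n)=\ell^2((\mathbf{Z}/2^n\mathbf{Z})^3)$. By the Fourier transform, $\lambda_{n+1}\cong\lambda_n\oplus\pi_n$, where $\pi_n$ acts on the span of the characters of $\mathbf{Z}^3$ of order exactly $2^{n+1}$. These characters form one $SL_3(\mathbf{Z})$-orbit. Hence $\pi_n$ is irreducible, of dimension $7\cdot8^n$.

Define an isomorphism $\phi:\Gamma_1\to\Gamma$ by $\phi(v,g):=(v/2,g)$. The operation $\pi\mapsto\mathrm{Ind}_{\Gamma_1}^\Gamma(\pi\circ\phi)$ sends $\lambda_n$ to $\lambda_{n+1}$, and hence $\pi_n$ to $\pi_{n+1}$. To perform it inside a factor, choose representatives $r_1,\dots,r_8$ of $\Gamma/\Gamma_1$ and write $gr_i=r_{g\cdot i}h(g,i)$ with $h(g,i)\in\Gamma_1$. For $\pi:\Gamma\to U(L)$ and a unital system $e=(e_{ij})$ of $8\times8$ matrix units in $\pi(\Gamma)'\cap L$, set
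\[ \pi^e(g):=\sum_{i=1}^8e_{g\cdot i,i}\,\pi(\phi(h(g,i))). \]

From now on, $M$ is a separable $\II$ factor. We realize $\pi_0$ in a unital copy of $M_7(\mathbf{C})$ in $M$. Inductively, we realize $\pi_{n+1}$ as $\pi_n^e$ for some $e$ in $\pi_n(\Gamma)'\cap M$. Then $F_n:=\pi_n(\Gamma)''$ is an increasing sequence of matrix subfactors, and $R_0:=(\bigcup_nF_n)''$ is a $\II$ subfactor of $M$. By Lemma \ref{kazh}, in every $\II$ factor containing $M$,
\begin{equation}
\label{discrete}
 d(\pi_m,\pi_n)\geq\delta(\pi_m,\pi_n)\geq1/\kappa\quad\text{for }m\neq n .
\end{equation}

For $\nu:\mathbf{N}\to\mathbf{N}$, set $\pi_\nu:=(\pi_{\nu(m)})_m:\Gamma\to U(M^\omega)$. By \eqref{gap}, $\pi_\nu(\Gamma)'\cap M^\omega$ is the factor $\prod_\omega(F_{\nu(m)}'\cap M)$. We call $\nu$ \emph{infinite} if $\lim_{m\to\omega}\nu(m)=\infty$. In this case,
\begin{equation}
\label{infinite}
 \pi_\nu(\Gamma)'\cap M^\omega\subset R_0'\cap M^\omega .
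\end{equation}

First, we code a sequence of matrices, together with its nonstandard terms.

\begin{lemm}
\label{rough}
For each $k$, there is a nonnegative formula $\psi(v,b)$ with the following property. Let $a_0,a_1,\dots$ be $k$-tuples of unitaries in $\bigcup_nF_n$. Then there are tuples $b_m$ in $M$, where $b_m$ depends only on $a_0,\dots,a_{m-1}$, such that the following holds. If $N\prec M^\omega$ contains $M$ and $b:=(b_m)_m$, and if $P$ is any $\II$ factor, then the values of $\psi$ in $N\vt P$ satisfy
\[ \psi(a_j,b)=0,\qquad\dist(v,\mathcal{A}^\omega)\leq\psi(v,b). \]
Here $\mathcal{A}^\omega$ is the set of all tuples $(a_{j(m)})_m$ in $M^\omega$, and the distance is taken in $M^\omega\vt P$.
\end{lemm}

\begin{proof}
Fix $m\geq1$, and take a matrix subfactor $F$ containing $a_0,\dots,a_{m-1}$. Enlarge it to a subfactor
\[ (F\otimes M_2(\mathbf{C}))^{\otimes m}\otimes M_m(\mathbf{C})\otimes M_m(\mathbf{C})\subset M, \]
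where $F$ sits in the first slot. Let $(f_{pq})$ be the matrix units of $M_2(\mathbf{C})$ in that slot. Write $a_j=(a_{j,1},\dots,a_{j,k})$ and set
\[ s_i:=\mathrm{diag}(a_{0,i},1)\otimes\cdots\otimes\mathrm{diag}(a_{m-1,i},1)\otimes1\otimes1 . \]
Let $z\in M_m(\mathbf{C})$ be the diagonal matrix of all $m$-th roots of unity. Set $t:=\Sigma\otimes z\otimes1$ and $t':=1\otimes1\otimes z$, where $\Sigma$ cyclically permutes the $m$ slots. We choose its direction so that $t^{-j}s_it^j$ has $\mathrm{diag}(a_{j,i},1)$ in the first slot. Then conjugation by $t^{-j}s_it^j$ sends $f_{12}$ to $a_{j,i}f_{12}$. Hence the polynomials
\[ q_i(x):=\sum_{l=1}^2f_{l1}(x^*s_ix)f_{12}(x^*s_i^*x)f_{2l} \]
satisfy $q(t^j)=a_j$ for $0\leq j<m$. They are $8$-Lipschitz on the unit ball.

Next, we single out the powers of $t$. Let $p_0,\dots,p_{m-1}$ be the minimal projections of $Z_m:=\{t\}''$. Realize $\pi_j$ in a unital matrix subfactor of $p_jMp_j$, and let $\rho$ be the sum of these representations. They are irreducible and inequivalent, so the center of $\rho(\Gamma)'\cap M$ is $Z_m$.

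The unitaries $t$, $t'$ and $tt'$ have the same distribution. Take $U,V\in U(M)$ with $UtU^*=t'$ and $VtV^*=tt'$, and set
\[ \gamma(x):=1-\mathrm{Re}\,\tau(x\,UxU^*\,Vx^*V^*). \]
For a contraction $x=\sum_jc_jt^j$ in $Z_m$, we have $\gamma(x)=1-\sum_j|c_j|^2\mathrm{Re}\,c_j$. If $\gamma(x)<1$, then some $j$ satisfies $\mathrm{Re}\,c_j\geq1-\gamma(x)$, so $\|x-t^j\|_2^2\leq2\gamma(x)$. In all cases,
\begin{equation}
\label{grouplike}
 \min_j\|x-t^j\|_2\leq2|\gamma(x)|^{1/2}.
\end{equation}
Let $b_m$ consist of $t,U,V,\rho,(s_i),(f_{pq})$. Define
\begin{gather*}
 \eta(x):=\kappa\zeta(x,\rho)+2\bigl(|\gamma(x)|+3\kappa\zeta(x,\rho)\bigr)^{1/2},\\
 \psi(v,b):=\inf_x\bigl(d(v,q(x))+8\eta(x)\bigr).
\end{gather*}

Now we use the same letters for the entries of $b$ in $M^\omega$. Set $Z:=\prod_\omega Z_m$, and let $T\subset Z$ be the set of all $(t_m^{j(m)})_m$. Then $q(T)\subset\mathcal{A}^\omega$. By Lemma \ref{kazh} and \L o\'s's theorem, the zero set of $\zeta(\cdot,\rho)$ in $M^\omega$ is the unit ball of $Z$. Since $N\prec M^\omega$, the center of $\rho(\Gamma)'\cap N$ is $Z\cap N$. As $P$ is a factor, this is also the center of $\rho(\Gamma)'\cap(N\vt P)$.

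Apply Lemma \ref{kazh} in $N\vt P$. It gives $\eta(t^j)=0$, so $\psi(a_j,b)=0$. It also shows that every contraction $x$ is within $\kappa\zeta(x,\rho)$ of a contraction of $Z$. Since $\gamma$ is $3$-Lipschitz, \eqref{grouplike} gives $\dist(x,T)\leq\eta(x)$. The required inequality follows.
\end{proof}

We want to remove the nonstandard terms. The following definition describes what is needed.

\begin{defi}
\label{adm}
Let $P$ be a $\II$ factor. The pair $(M,P)$ is admissible if there are $c>0$ and a nonnegative formula $\sigma(v)$ with parameters in $M\vt P$ such that, for all $\omega$ and all $M\subset N\prec M^\omega$, its values in $N\vt P$ satisfy the following.

\textup{(1)} $\sigma(\pi_n)=0$ for all $n\in\mathbf{N}$.

\textup{(2)} $\sigma(v)+d(v,\pi_\nu)\geq c$ for all tuples $v$ in $N\vt P$ and all infinite $\nu$.
\end{defi}

The next lemma is the restriction on inner automorphisms announced in the introduction.

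\begin{lemm}
\label{sep}
Let $N$ be a $\II$ factor satisfying \eqref{nil}, let $B\subset N$ be a $\II$ subfactor and let $P$ be a $\II$ factor. Then every unitary $u\in N\vt P$ satisfies
\[ \max_i\dist\bigl(u^*w_iu,\ B'\cap(N\vt P)\bigr)\geq\frac1{8K^2}. \]
\end{lemm}

\begin{proof}
Let $\beta$ be the left hand side, and let $E$ be the expectation onto $(B'\cap N)\vt P$. Set $h_i:=u^*w_iu-E(u^*w_iu)$. Fix $\eta>0$. Choose a contraction $u_0=\sum_{j=1}^rx_j\otimes y_j$ with $\|u-u_0\|_2<\eta$, where the $y_j$ are orthonormal in $L^2(P)$.

Apply Theorem \ref{lq} to the set $\mathcal{F}$ consisting of all $x_j^*x_l$, $h_i^*h_i$, $h_ih_i^*$ and $|u-u_0|^2$. We obtain $e\in B$ with $\tau(e)\leq1/r$. Below, $o(1)$ refers to $\epsilon\to0$ with $u_0$ fixed.

Let $f\in eBe$ be any projection of trace $\tau(e)/2$. Since $B$ is a factor, $\tau(fE(z))=\tau(f)\tau(z)$. Hence $|\tau(fz)-\tau(f)\tau(z)|\leq\sqrt2\epsilon\tau(f)$ for $z\in\mathcal{F}$. It follows that
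\begin{gather*}
 \|[ufu^*,w_i]\|_1=\|[f,h_i]\|_1\leq\|f\|_2(\|fh_i\|_2+\|h_if\|_2)\leq(2\beta+o(1))\tau(f),\\
 \|ufu^*-u_0fu_0^*\|_1\leq2\|f\|_2\|(u-u_0)f\|_2\leq(2\eta+o(1))\tau(f).
\end{gather*}
Applying $\mathrm{id}\otimes\tau$, we obtain
\begin{equation}
\label{l1}
 \Bigl\|\Bigl[\sum_jx_jfx_j^*,w_i\Bigr]\Bigr\|_1\leq(2\beta+4\eta+o(1))\tau(f).
\end{equation}

We equip $M_r(N)$ with the nonnormalized trace $\mathrm{Tr}\otimes\tau$, and embed $N$ diagonally in it. Consider the row $T:=(x_1e,\dots,x_re)$ and the positive matrix $G:=(E(x_j^*x_l))_{j,l}$. This matrix commutes with $B$, and $(\mathrm{Tr}\otimes\tau)(Gz)=\|u_0\|_2^2\tau(z)$ for $z\in B$. By the Powers--St\o rmer inequality,
\[ \bigl\||T|-G^{1/2}e\bigr\|_2^2\leq\|T^*T-Ge\|_1\leq r^2\epsilon\tau(e). \]
Since $r\tau(e)\leq1$ and $N$ is a factor, the polar part of $T$ extends to a row $V$ with $T=V|T|$ and $V^*V=\mathrm{diag}(e,\dots,e)$. Define a positive linear map $\Lambda:eBe\to N$ by $\Lambda(z):=VG^{1/2}zV^*$. Then
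\[ \Lambda(z)\Lambda(z')=VGzz'V^*,\qquad\|\Lambda(z)\|_2=\|u_0\|_2\|z\|_2 . \]
The element $\sum_jx_jfx_j^*=V|T|f|T|V^*$ is within $o(1)\tau(f)$ of $\Lambda(f)^2$ in $\|\cdot\|_1$. So \eqref{l1} and the Powers--St\o rmer inequality give
\[ \|[\Lambda(f),w_i]\|_2^2\leq(2\beta+4\eta+o(1))\tau(f). \]

Finally, take a partial isometry $v\in eBe$ with $v^2=0$ and $v^*v+vv^*=e$. For $\lambda^4=1$, the element $f_\lambda:=(e+\bar\lambda v+\lambda v^*)/2$ is a projection of trace $\tau(e)/2=\|v\|_2^2$, and $v=\frac12\sum_\lambda\lambda f_\lambda$. Since $\Lambda(v)^2=0$, inequality \eqref{nil} yields
\[ (1-\eta)\|v\|_2\leq\|\Lambda(v)\|_2\leq2K(2\beta+4\eta+o(1))^{1/2}\|v\|_2 . \]
Letting $\epsilon\to0$ and then $\eta\to0$, we obtain $1\leq8K^2\beta$.
\end{proof}

\begin{lemm}
\label{pairs}
Let $P$ be a separable $\II$ factor.

\textup{(1)} If $M$ is non-McDuff, then $(M,P)$ is admissible.

\textup{(2)} For arbitrary $M$, there is a separable $Q\equiv P$ such that $(M,Q)$ is admissible.
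\end{lemm}

\begin{proof}
(1) Take $w_i$ and $K$ from Theorem \ref{marr}, or from Example \ref{afp} for the factors considered there. Set
\[ \sigma(v):=\frac12\inf_{u\text{ unitary}}\max_{g\in S,\,i}\|[uv_gu^*,w_i]\|_2,\qquad c:=\frac1{16\kappa K^2}. \]
A unitary of $N\vt P$ moves $F_n$ into $1\otimes P$, so $\sigma(\pi_n)=0$. Suppose that $\sigma(v)+d(v,\pi_\nu)<c$ for an infinite $\nu$. Then some unitary $u$ satisfies $c_{\pi_\nu}(u^*w_iu)<2c$ for all $i$. By \eqref{gap} and \eqref{infinite}, each $u^*w_iu$ is at distance less than $2\kappa c$ from $R_0'\cap(M^\omega\vt P)$. This contradicts Lemma \ref{sep} for $R_0\subset M^\omega$.

(2) Construct representations $\pi_n'$ in $P$ as we did in $M$. Fix a free ultrafilter $\omega'$, and let $b'\in P^{\omega'}$ be given by Lemma \ref{rough} for the sequence $(\pi_n')$. Take a separable $Q\prec P^{\omega'}$ containing $P$ and $b'$. Set $\sigma(v):=\inf_{u\text{ unitary}}\psi(uvu^*,b')$ and $c:=1/\kappa$. Since $\pi_n$ and $\pi_n'$ are conjugate in $N\vt Q$, we have $\sigma(\pi_n)=0$.

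Suppose that $\sigma(v)+d(v,\pi_\nu)<c$ for an infinite $\nu$. By Lemma \ref{rough}, we have $\delta(\pi_\nu,\pi_\mu')<1/\kappa$ in $M^\omega\vt P^{\omega'}$ for some $\mu:\mathbf{N}\to\mathbf{N}$. By Lemma \ref{kazh}, $u\pi_\nu u^*=\pi_\mu'$ for a unitary $u$. Then $u^*M^\omega u$ commutes with $\pi_\nu$, and hence with $R_0$ by \eqref{infinite}. Thus $uR_0u^*\subset1\otimes P^{\omega'}$. However, if $z_n\in U(R_0)$ tends weakly to $0$, approximating $u$ by finite sums of elementary tensors gives $\|(\tau\otimes\mathrm{id})(uz_nu^*)\|_2\to0$. This is a contradiction.
\end{proof}

For $B\subset\mathbf{N}^r$, set $\pi(B):=\{(\pi_{n_1},\dots,\pi_{n_r})\mid(n_1,\dots,n_r)\in B\}$. If $B$ is nonempty, enumerate it, allowing repetitions, and apply Lemma \ref{rough} to the resulting enumeration of $\pi(B)$. We call the tuple $b\in M^\omega$ so obtained a \emph{code} of $B$.

\begin{theo}
\label{code}
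Let $(M,P)$ be admissible. For each $r$, there is a nonnegative formula $\Psi_r(v,b)$, involving the parameters of $\sigma$, with the following property. If $N\prec M^\omega$ contains $M$ and a code $b$ of $B\subset\mathbf{N}^r$, then
\[ \Psi_r(v,b)=\dist(v,\pi(B))\quad\text{in }N\vt P . \]
\end{theo}

\begin{proof}
Write $v=(v_1,\dots,v_r)$ and set $\psi'(v,b):=(1+2/c)(\psi(v,b)+\sum_l\sigma(v_l))$. This vanishes on $\pi(B)$. Let $\epsilon>0$. Lemma \ref{rough} gives $a=(\pi_{\nu_1},\dots,\pi_{\nu_r})$ with $d(v,a)\leq\psi(v,b)+\epsilon$ and $(\nu_1(m),\dots,\nu_r(m))\in B$ for all $m$. If no $\nu_l$ is infinite, then $a\in\pi(B)$. Otherwise, $\psi(v,b)+\epsilon+\sum_l\sigma(v_l)\geq c$. Since $d\leq2$ and $\epsilon$ is arbitrary, we obtain $\dist(v,\pi(B))\leq\psi'(v,b)$. Hence $\Psi_r(v,b):=\inf_{v'}(d(v,v')+\psi'(v',b))$ has the required property.
\end{proof}

\section{Elementary equivalence of tensor products}

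We now use the definable sets of the previous section to distinguish tensor products. Our goal is the following.

\begin{theo}
\label{main}
Let $M$ and $P$ be separable $\II$ factors.

\textup{(1)} If $M$ is non-McDuff, then there is a separable $\II$ factor $N\equiv M$ with $N\vt P\not\equiv M\vt P$.

\textup{(2)} In general, there are separable $\II$ factors $N\equiv M$ and $Q\equiv P$ with $N\vt Q\not\equiv M\vt P$.
\end{theo}

Until the proof of this theorem, $(M,P)$ is an admissible pair of separable factors. The difficulty is that Theorem \ref{code} uses parameters, which elementary equivalence need not respect. So we begin by showing that the copy of $\mathbf{N}$ is unique up to unitary conjugacy.

Let $L=N\vt P$, where $N\prec M^\omega$ contains $M$ and codes of $\mathbf{N}$ and of the successor relation. Then $I:=\{\pi_n\}$ is definable in $L$, and we identify it with $\mathbf{N}$. A relation on $I$ is called \emph{definable} if its indicator function is the restriction of a formula with parameters in $L$. For $L\prec\mathcal{C}$, we use the same word for relations on $I^*$ and parameters in $\mathcal{C}$.

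By \eqref{discrete}, equality is definable, by $\max(0,1-\kappa d)$. So is every relation with a code in $N$, by $\max(0,1-\kappa\Psi_r)$. Definable relations are closed under first-order operations: negation, conjunction and existential quantification correspond to $1-t$, $\min$ and $\sup$ over $I$. A definable relation $B$ on $I$ extends, by the same formula, to a relation $B^*$ on $I^*$.

\begin{lemm}
\label{transfer}
Let $L\prec\mathcal{C}$. Let $B$ be a finite family of definable relations on $I$, and let $H$ be a finite family of definable relations on $I^*$. If a sentence $\Phi$ of ordinary first-order logic holds in $(I^*,B^*,H)$, then it holds in $(I,B,H')$ for some family $H'$ of relations on $I$. In particular, a definable subset of $I^*$ which contains $\pi_0$ and is closed under successor equals $I^*$.
\end{lemm}

\begin{proof}
Let $\beta_i(\cdot,y)$, with $y$ in $\mathcal{C}$, give the indicators of the members of $H$. Take a continuous function $h$ with $h=0$ on $(-\infty,1/3]$ and $h=1$ on $[2/3,\infty)$. Translate $\Phi$ into a formula $\widehat\Phi(y)$ as above, using $h\circ\beta_i$ for the members of $H$. Set $\epsilon(y):=\max_i\sup_I\min(|\beta_i|,|1-\beta_i|)$.

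In $\mathcal{C}$, we have $\epsilon(y)=0$ and $\widehat\Phi(y)=1$. Hence some $y'$ in $L$ satisfies $\epsilon(y')<1/3$ and $\widehat\Phi(y')>0$. Then the functions $h\circ\beta_i(\cdot,y')$ are the indicators of a family $H'$, and $\widehat\Phi(y')$ is the truth value of $\Phi$ in $(I,B,H')$. For the last assertion, let $\Phi$ say that $H$ is a counterexample to induction.
\end{proof}

\begin{lemm}
\label{compare}
Let $L_1$ and $L_2$ be two factors of the above form, embedded in any way into a common saturated extension $\mathcal{C}$. Then unitary conjugacy defines a bijection $\iota:I_1^*\to I_2^*$. It preserves the initial element and the successor, and both $\iota$ and $\iota^{-1}$ carry definable relations to definable relations.
\end{lemm}

\begin{proof}
The following properties pass from $I_i$ to $I_i^*$.

(i) Every element is a homomorphism of $\Gamma$ whose relative commutant is a factor. Indeed, each group relation is expressed by a formula. By Lemma \ref{kazh}, factoriality is expressed by the inequality $\|x-\tau(x)\|_2\leq\kappa\zeta(x,\pi)$ for all contractions $x$.

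(ii) We have $d\leq2\kappa\delta$. Hence distinct elements are not conjugate.

(iii) Every element $\pi$ has a unique successor, and it equals $\pi^e$ for some matrix units $e$ commuting with $\pi$. Here exact matrix units exist because infima are attained in $\mathcal{C}$.

By (i) and Lemma \ref{kazh}, $\max(0,1-\kappa\delta)$ is the indicator of unitary conjugacy on $I_1^*\times I_2^*$. So the set $J$ of elements of $I_1^*$ which have a conjugate in $I_2^*$ is definable. It contains $\pi_0$, because unital embeddings of $M_7(\mathbf{C})$ into $\mathcal{C}$ are conjugate.

Let $\pi\in J$ and $\rho=u\pi u^*\in I_2^*$, and let $\pi^e$ and $\rho^{e'}$ be their successors. The systems $e$ and $u^*e'u$ lie in the finite factor $\pi(\Gamma)'\cap\mathcal{C}$, so they are conjugate there. Hence $\pi^e$ and $\rho^{e'}$ are conjugate. By Lemma \ref{transfer}, $J=I_1^*$. By symmetry and (ii), we obtain the bijection $\iota$. The last assertion holds because the indicator of its graph is a formula.
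\end{proof}

Set
\[ \chi(v,b):=\max\Bigl(0,\ \|b_0\|_2-\kappa\inf_{u\text{ unitary}}\Psi_1(uvu^*,b_1)\Bigr), \]
where the tuple of variables $b$ consists of $b_0$, $b_1$ and variables for the parameters of $\sigma$. In every $\II$ factor, $\chi(v,b)$ depends only on $b$ and the unitary conjugacy class of $v$. For \emph{every} $Y\subset\mathbf{N}$, there is a tuple $b_Y$ with
\begin{equation}
\label{all}
 \chi(\pi_n,b_Y)=1_Y(n)\quad\text{in }M^\omega\vt P .
\end{equation}
Indeed, by Theorem \ref{code} and \eqref{discrete}, we can take $b_0=1$ and a code $b_1$ of $Y$. If $Y$ is empty, we take $b_0=0$.

\begin{lemm}
\label{collapse}
Let $L=N\vt P$ be as above and suppose that $L\equiv M^\omega\vt P$. Then for every $Y\subset\mathbf{N}$ which is definable in $L$, there is a tuple $b$ in $L$ with $|\chi(\pi_n,b)-1_Y(n)|<1/4$ for all $n$.
\end{lemm}

\begin{proof}
Apply Lemma \ref{compare} to $L_1:=L$ and $L_2:=M^\omega\vt P$. The indicator of $\iota(Y^*)\subset I_2^*$ is $\beta(\cdot,y)$ for a formula $0\leq\beta\leq1$ and a tuple $y$ in $\mathcal{C}$. For any $y'$ in $L_2$, we can apply \eqref{all} to $\{n\mid\beta(\pi_n,y')\geq1/2\}$. Hence $L_2$ satisfies
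\[ \sup_{y'}\inf_b\sup_{\rho\in I_2}\Bigl(|\chi(\rho,b)-\beta(\rho,y')|-\min\bigl(\beta(\rho,y'),1-\beta(\rho,y')\bigr)\Bigr)\leq0 . \]
The same holds in $\mathcal{C}$. Taking $y'=y$, we find $b$ in $\mathcal{C}$ such that $\chi(\cdot,b)$ is the indicator of $\iota(Y^*)$ on $I_2^*$. By conjugation invariance, it is the indicator of $Y^*$ on $I_1^*$. Since $L_1\prec\mathcal{C}$, we conclude that $\inf_b\sup_n|\chi(\pi_n,b)-1_Y(n)|=0$ in $L_1$.
\end{proof}

We will contradict this lemma by choosing $N$ so that $N\vt P$ can define its own description. A relation on $\mathbf{N}$ is \emph{arithmetical in} $X\subset\mathbf{N}$ if it is first-order definable in $(\mathbf{N},+,\times,X)$, or equivalently, computable from a finite iterate of the Turing jump of $X$. A family $(r_i)$ of real numbers is arithmetical in $X$ if $\{(i,q)\mid q\in\mathbf{Q},\ r_i<q\}$ is. Such families are closed under computably given algebraic operations, and under $\sup$, $\inf$ and limits over an integer index. We call a $\II$ factor \emph{$X$-arithmetical} if it has a generating sequence whose $*$-moments have real and imaginary parts arithmetical in $X$. This property passes to tensor products.

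\begin{lemm}
\label{arith}
Let $L$ be an $X$-arithmetical $\II$ factor, and realize each $\pi_n$ in a unital matrix subfactor of $L$. Then there are a dense sequence $(b^{(m)})$ of tuples of contractions and a function $\widetilde\chi:\mathbf{N}^2\to\mathbf{Q}$, arithmetical in $X$, with
\[ |\widetilde\chi(n,m)-\chi(\pi_n,b^{(m)})|<1/8\quad\text{for all }n,m . \]
\end{lemm}

\begin{proof}
A $*$-polynomial $z$ over $\mathbf{Q}(i)$ in the generators is a contraction if and only if $\tau((z^*z)^k)\leq1$ for all $k$. So these contractions can be listed arithmetically in $X$. By Kaplansky's theorem, they form a dense subset $\mathcal{D}$ of the unit ball. Let $(b^{(m)})$ list the tuples from $\mathcal{D}$. Quantifiers can be restricted to $\mathcal{D}$, so the values on $\mathcal{D}$ of any fixed rational formula are arithmetical in $X$.

The matrix coefficients $\pi_n(g)_{ij}$ in the basis of characters are computable. For a tuple $v$ from $\mathcal{D}$, we have
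\[ \delta(v,\pi_n)=\sup_k\inf_e\max_{g\in S}\Bigl\|v_g-\sum_{i,j}\pi_n(g)_{ij}e_{ij}\Bigr\|_2, \]
where $e$ runs over the families in $\mathcal{D}$ which satisfy the relations of unital matrix units up to $1/k$ in $\|\cdot\|_2$. This holds because approximate matrix units are close to exact ones, and exact ones are all conjugate. Hence $\delta(v,\pi_n)$ is arithmetical in $X$, as a function of $v$ and $n$.

For a small $\epsilon>0$, let $v^{(n)}$ be the first tuple from $\mathcal{D}$ with $\delta(v^{(n)},\pi_n)<\epsilon$. Let $\chi_0$ be a rational formula within $\epsilon$ of $\chi$. Since $\chi$ is uniformly continuous and conjugation invariant, a rational $\epsilon$-approximation of $\chi_0(v^{(n)},b^{(m)})$ serves as $\widetilde\chi(n,m)$.
\end{proof}

\begin{lemm}
\label{model}
There are a nonempty set $X\subset\mathbf{N}$, a free ultrafilter $\omega$ and a separable factor $M\subset N\prec M^\omega$ with the following properties.

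\textup{(1)} The factor $N\vt P$ is $X$-arithmetical.

\textup{(2)} The factor $N$ contains a code of every nonempty $X$-computable relation.
\end{lemm}

\begin{proof}
For each $r$ and each finite list $\ell$ of elements of $\mathbf{N}^r$, fix the tuple $b(\ell)$ in $M$ which Lemma \ref{rough} attaches to the corresponding list of representations. Take a dense sequence $(y_i)$ in the unit ball of $M$ which includes the entries of all $b(\ell)$. Choose a nonempty $X$ which computes the following countable data: the indices of the entries of $b(\ell)$; the values of all rational formulas at all tuples from $(y_i)$, to any precision; and the $*$-moments of a generating sequence of $P$, to any precision.

List the $X$-computable subsets of $\mathbf{N}$ as $B_0,B_1,\dots$, arithmetically in $X$. Set $C_0:=\mathbf{N}$. Let $C_{k+1}$ be $C_k\cap B_k$ if this set is infinite, and $C_k\setminus B_k$ otherwise. Set $m_0:=0$, and let $m_{k+1}$ be the least element of $C_{k+1}$ above $m_k$. This recursion is computable from a finite jump of $X$. Every $X$-computable set contains almost all $m_k$ or only finitely many of them. Hence every bounded $X$-computable sequence of numbers converges along $(m_k)$. Let $\omega$ be a free ultrafilter containing $\{m_k\mid k\in\mathbf{N}\}$.

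Let $\mathcal{D}\subset M^\omega$ be the set of all $(y_{f(m)})_m$ with $f$ total and $X$-computable, and set $N:=\mathcal{D}''$. Then $M\subset N$. A nonempty $X$-computable relation has an $X$-computable enumeration, and the entries of the corresponding code lie in $\mathcal{D}$. This gives (2).

The total $X$-computable functions can be listed arithmetically in $X$, and the $*$-moments of $\mathcal{D}$ are limits along $(m_k)$. Hence $N$ is $X$-arithmetical, which gives (1).

It remains to show $N\prec M^\omega$. Let $\varphi(y,x)$ be a rational formula and let $x=(x_m)$ be a tuple from $\mathcal{D}$. Using $X$, we can search for $f(m)$ with
\[ \varphi(y_{f(m)},x_m)<\inf_y\varphi(y,x_m)+1/(m+1). \]
By \L o\'s's theorem, $\inf_y\varphi(y,x)$ in $M^\omega$ is therefore attained in $\mathcal{D}$. Taking $\varphi=\|y-p(x)\|_2^2$, we see that $\mathcal{D}$ contains every contraction which is a $*$-polynomial over $\mathbf{Q}(i)$ in its elements. So $\mathcal{D}$ is dense in the unit ball of $N$, and the Tarski--Vaught test applies.
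\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
First, let $(M,P)$ be admissible, and take $X$, $\omega$ and $N$ from Lemma \ref{model}. We claim that $N\vt P\not\equiv M^\omega\vt P$. Apply Lemma \ref{arith} to $L:=N\vt P$, and set
\[ Y:=\{n\mid\widetilde\chi(n,n)<1/2\}. \]
This set is arithmetical in $X$. The factor $N$ contains codes of $\mathbf{N}$, of $X$ and of the graphs of successor, $+$ and $\times$. Hence $Y$ is definable in $L$.

Suppose that the claim fails. By Lemma \ref{collapse} and the uniform continuity of $\chi$, some $m$ satisfies $|\chi(\pi_n,b^{(m)})-1_Y(n)|<1/3$ for all $n$. Then $|\widetilde\chi(m,m)-1_Y(m)|<1/2$. This contradicts the definition of $Y$, whether or not $m\in Y$. The claim follows.

Next, choose separable factors $N_k\prec M^\omega$ and $L_k\prec M^\omega\vt P$ with $N_k\vt P\subset L_k\subset N_{k+1}\vt P$. This is possible because each element of $M^\omega\vt P$ lies in $B\vt P$ for a separable $B\subset M^\omega$. Then $N':=(\bigcup_kN_k)''$ satisfies $N'\prec M^\omega$ and $N'\vt P\prec M^\omega\vt P$. Thus $N\equiv N'\equiv M$, while $N\vt P\not\equiv N'\vt P$.

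If $M$ is non-McDuff, this applies to $(M,P)$ by Lemma \ref{pairs}(1). At least one of $N\vt P$ and $N'\vt P$ is not elementarily equivalent to $M\vt P$, which proves (1). For (2), apply the same argument to the pair $(M,Q)$ of Lemma \ref{pairs}(2). At least one of $N\vt Q$ and $N'\vt Q$ is not elementarily equivalent to $M\vt P$.
\end{proof}

\begin{rema}
The McDuff property is invariant under elementary equivalence by Farah--Hart--Sherman \cite{FHS3}. Hence a separable $\II$ factor $M$ is McDuff if and only if $N\vt R\equiv M\vt R$ for every separable $N\equiv M$. By Theorem \ref{main}(2), the factors elementarily equivalent to $R$ are nevertheless not closed under tensor products.
\end{rema}

For concrete factors, we can name the counterexample. Call a factor \emph{arithmetical} if it is $\emptyset$-arithmetical.

\begin{theo}
\label{explicit}
Let $M$ and $P$ be arithmetical $\II$ factors, and assume that $M$ is non-McDuff. Then $M\vt P\not\equiv M^\omega\vt P$ for every free ultrafilter $\omega$ on $\mathbf{N}$.
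\end{theo}

\begin{proof}
Let $Y$ be the set of G\"odel numbers of the true sentences of arithmetic. It is not arithmetical, but it is the only set satisfying the inductive clauses for truth, which form one first-order condition (Chapters 17 and 23 of Boolos--Burgess--Jeffrey \cite{BBJ}). Adding the recursion equations for $+$ and $\times$, we get a sentence $\Phi$ such that $(+,\times,Y)$ is the only triple of relations on $(\mathbf{N},0,\text{successor})$ satisfying $\Phi$.

Suppose that $L_0:=M\vt P$ and $L:=M^\omega\vt P$ have a common saturated extension $\mathcal{C}$. Let $b$ be the tuple in $L$ consisting of $b_Y$ and codes of $\mathbf{N}$, successor, $+$ and $\times$. Let $b'\in\mathcal{C}$ have the same type as $b$. It is the image of $b$ under a second elementary embedding of $L$, so Lemma \ref{compare} applies. Pull back the second copy of $(+^*,\times^*,Y^*)$ by $\iota$. This gives a definable triple on $I^*$ satisfying $\Phi$. By Lemma \ref{transfer} and the uniqueness above, it equals $(+^*,\times^*,Y^*)$. By conjugation invariance of $\chi$, we obtain
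\[ \Delta(b'):=\sup_{\pi\in I^*}|\chi(\pi,b_Y')-\chi(\pi,b_Y)|=0 . \]

By saturation, there are a nonnegative formula $\varphi$ without parameters and $\epsilon>0$ such that $\varphi(b)=0$, and $\Delta(b')<1/4$ for every $b'\in\mathcal{C}$ with $\varphi(b')<\epsilon$. Since $L_0\equiv L$, such a tuple $b'$ exists in $L_0$. The copies of $\pi_n$ in $L_0$ and in $L$ are conjugate in $\mathcal{C}$. Hence $|\chi(\pi_n,b_Y')-1_Y(n)|<1/4$ holds in $L_0$ for all $n$. Apply Lemma \ref{arith} to $L_0$, and choose $b^{(m)}$ sufficiently close to $b_Y'$. Then $Y=\{n\mid\widetilde\chi(n,m)>1/2\}$ is arithmetical, a contradiction.
\end{proof}

\begin{exam}
The factor $R$ is arithmetical. So is $L(G)$ for every finitely generated ICC group $G$ with solvable word problem. This includes $L(\mathbf{F}_2)$. It also includes the factor of Example \ref{afp}: for the Bernoulli shift $\alpha$, it is the group factor of $(\bigoplus_{\mathbf{Z}}\mathbf{Z}/2\mathbf{Z})\rtimes\mathbf{F}_2$. Hence
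\[ L(\mathbf{F}_2)\vt R\not\equiv L(\mathbf{F}_2)^\omega\vt R,\qquad(A*_DA)\vt R\not\equiv(A*_DA)^\omega\vt R . \]
\end{exam}

\bigskip

Together with the theorem of Farah--Ghasemi, Theorem \ref{main} shows that tensoring with a separable finite factor $P$ preserves elementary equivalence exactly when $P$ is of type I. The difference is that a $\II$ factor contains matrix subfactors of all sizes, so that one quantifier over $M\vt P$ searches through all of them. We have used the factoriality of $P$ in Lemma \ref{rough}, and we do not decide here whether the same characterization holds for algebras $P$ with nontrivial center.

\end{document}
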